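\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\DD{\mathcal{D}}
\def\II{\mathcal{I}}
\def\JJ{\mathcal{J}}
\def\RR{\mathcal{R}}
\def\SS{\mathcal{S}}
\def\yy{\mathbf{y}}
\def\one{\mathbf{1}}
\def\fav{\operatorname{Fav}}

\begin{document}

\title{Product Cantor sets with the smallest possible Favard length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\L}aba and Zhai conjectured that if all projections of a 1-dimensional product Cantor set have measure zero, then its $n$-th iteration has Favard length $O(1/n)$, matching Mattila's lower bound. We prove this conjecture. More precisely, the Favard length is of order $1/n$ if and only if no projection is a finite union of intervals.
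\end{abstract}

\section{Introduction}

Fix an integer $K$ and digit sets $A,B\subset\{0,\dots,K-1\}$ with $|A|,|B|\ge2$ and $|A||B|=K$. Put
$$
\DD=A\times B,\qquad \DD_n=\DD+K\DD+\dots+K^{n-1}\DD,\qquad E_n=K^{-n}\big(\DD_n+[0,1]^2\big).
$$
The sets $E_n$ decrease to a purely unrectifiable Cantor set $E_\infty$ of positive and finite length. With $\pi_\theta(x,y)=x\cos\theta+y\sin\theta$, their Favard length is
$$
\fav(E_n)=\int_0^\pi|\pi_\theta E_n|\,d\theta .
$$
By Besicovitch's theorem this tends to $0$. The problem is to find out how fast.

Mattila \cite{Mat} showed that $\fav(E_n)\ge c/n$. For the four-corner set ($K=4$, $A=B=\{0,3\}$), Bateman and Volberg \cite{BV} raised this to $c\log n/n$, using the fact that one projection of that set is an interval. Upper bounds begin with Peres and Solomyak \cite{PS}. Nazarov, Peres and Volberg \cite{NPV} obtained $n^{-1/6+\epsilon}$ for the four-corner set. {\L}aba and Zhai \cite{LZ}, building on the tiling results of \cite{Ke,LW}, proved a power bound whenever some projection of $E_\infty$ has positive measure. Other digit sets were treated under arithmetic hypotheses in \cite{BLV,LM}, and the bound $e^{-c\sqrt{\log n}}$ of \cite{BoV} needs no such hypotheses. Marshall \cite{Mar} recently reached the exponent $1/5-\epsilon$ for the four-corner set, and about $0.34$ for one special product set.

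For each $\alpha<1$, a self-similar set with rotations and decay $n^{-\alpha}$ is constructed in \cite{JMMR}. The order $1/n$ is known for random Cantor sets \cite{PS,CSS}, but none of these papers attains it for a deterministic set.

In the introduction to \cite{LZ} it is conjectured that $\fav(E_n)\le C/n$ if every projection of $E_\infty$ has measure zero. We prove this, and we identify all product sets for which Mattila's bound is sharp.

\begin{theorem}\label{main}
Let $E_n$ be as above, $n\geq2$.

(a) If no projection of $E_\infty$ is a finite union of intervals, and in particular if all projections have measure zero, then
$$c\,n^{-1}\le\fav(E_n)\le C\,n^{-1}.$$

(b) If some projection of $E_\infty$ is a finite union of intervals, then for all $\epsilon>0$
$$c\,n^{-1}\log n\le\fav(E_n)\le C_\epsilon\, n^{-1+\epsilon}.$$
\end{theorem}

Write $A(x)=\sum_{a\in A}x^a$, and similarly for $B$. The proof shows that we are in case (a) whenever $A(x)B(x)$ has a nonzero root that is not a root of unity. Thus a projection of positive measure need not slow down the decay. For example, let $K=6$, $A=\{0,1,5\}$, $B=\{0,3\}$. Then $A+B$ is a complete residue system modulo $6$, so $|\pi_{\pi/4}E_\infty|>0$. But $A(x)=(1+x+x^2)(1-x^2+x^3)$ has a root in $(-1,0)$, so $\fav(E_n)$ is of order $1/n$. We do not close the gap between the two bounds in (b), and our proof does use the product structure.

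We first show that the squared $L^2$ norm of the projected counting function grows at an asymptotic rate $h(\theta)$. This rate plays the part of the variance of a critical branching process, as in the random models of \cite{PS,CSS}. We then bound $|\pi_\theta E_n|$, roughly, by $1/(nh(\theta))$. The main difficulty is to prove that $1/h$ is integrable. To do so we bound a Riesz product from below by Jensen's inequality, instead of removing the set where it is small as in \cite{NPV,LZ,BLV}. In general this just fails to give integrability. We gain a power by changing the measure in Jensen's inequality, which is possible unless a certain cohomological equation is solvable. A solution of that equation produces a projection that is a finite union of intervals.

The counting function, its Fourier representation and the use of high stacks of squares come from \cite{NPV}. The lower bound in (b) follows the scheme of \cite{BV}. Upgrading a gain in dimension to absolute continuity through a convolution structure is in the spirit of \cite{SS}. Digit sets that generate finite unions of intervals go back to Odlyzko \cite{Od}. No result of these papers is used in the proofs.

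Section \ref{s2} fixes notation. Section \ref{s3} deduces the upper bounds from three propositions, which are proved in Sections \ref{s4}--\ref{s6}. The lower bounds are in Section \ref{s7}.

\section{Preliminaries}\label{s2}

Constants $C,c>0$, and those implicit in $\lesssim$ and $\approx$, may depend on $K,A,B$ and change from line to line. Note that $K\ge4$. We write $e(x)=e^{2\pi ix}$, $\widetilde f(x)=f(-x)$, $z_\theta=\pi_\theta(z)$ and $L_n=|\pi_\theta E_n|$, and usually suppress the dependence on $\theta$. Integrals in $\theta$ are over the full circle unless stated otherwise. We often use the elementary estimates
\begin{equation}\label{ang}
|\{\theta:|z_\theta|\le\lambda\}|\approx\min\Big(1,\frac{\lambda}{|z|}\Big),\qquad
\int|G(z_\theta)|\,d\theta\lesssim\frac{\|G\|_1}{|z|},
\end{equation}
the second for $G$ supported in $[-|z|/2,|z|/2]$.

Let $\mu$ be the natural probability measure on $E_\infty$ and $\mu^k$ the uniform probability measure on $K^{-k}\DD_k$. Their projections are $\nu=\nu^\infty$ and $\nu^k$. Then $\widehat\nu(\xi)=\widehat{\nu^k}(\xi)\widehat\nu(K^{-k}\xi)$, and $|\widehat{\nu^k}|$ decreases with $k$. Let $\varphi(x)=\frac18(1-|x|/8)_+$, so that $0\le\widehat\varphi(K\xi)\le\widehat\varphi(\xi)$. Our counting function, its energy and the energy increment are
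$$
f_n=\nu*K^n\varphi(K^n\cdot)\quad(n\ge-1),\qquad Q_n=\|f_n\|_2^2,\qquad g_n=Q_n-Q_{n-1}.
$$
For $n\ge0$, the set $S_n=\{f_n>0\}\subset[-10,10]$ is the $8K^{-n}$-neighbourhood of $\pi_\theta E_\infty$. Its $K^{-n}$-neighbourhood has measure $\lesssim L_n$, because $\pi_\theta E_n$ is a union of intervals of length at least $K^{-n}$. We have $f_0\ge1/64$ on $[-5,5]$, and
\begin{equation}\label{ss}
f_{n+k}(x)=\sum_{w\in\DD_k}f_n(K^kx-w_\theta).
\end{equation}

For $z\in\zz^2$ let $\gamma_k(z)=K^{-k}\#\{(w,w')\in\DD_k^2:w-w'=z\}$. For $k\ge1$, the difference $\sigma_k=\gamma_k-\gamma_{k-1}$ counts in the same way the pairs whose leading digits differ. Put $\gamma=\lim\gamma_k\le1$. We regard these symmetric functions as measures on $\zz^2$, and write
$$
\sigma_k[\psi]=\sum_z\sigma_k(z)\psi(z_\theta),\qquad \sigma_k*\psi(x)=\sum_z\sigma_k(z)\psi(x+z_\theta).
$$
The measure $\gamma_s$ has mass $K^s$ and lives on $(-K^s,K^s)^2$. Separating the last $s$ digits gives
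\begin{equation}\label{fac}
\sum_z\gamma_{k+s}(z)F(z)=\sum_{z,z'}\gamma_k(z)\gamma_s(z')F(K^sz+z').
\end{equation}
The same holds with $\sigma_{k+s},\sigma_k$, or with $\gamma,\gamma$, in place of $\gamma_{k+s},\gamma_k$. By (\ref{ss}),
\begin{equation}\label{Qk}
Q_{n+k}=\sum_z\gamma_k(z)\,f_n*\widetilde f_n(z_\theta),\qquad g_k=\sigma_k[f_0*\widetilde f_0]\quad(k\ge1).
\end{equation}

\begin{lemma}\label{basic}
(a) We have $Q_k\lesssim\gamma_k\{|z_\theta|\le20\}$. For $\lambda\ge1$ and $v\in\rr$,
$$\gamma_k\{|z_\theta-v|\le\lambda\}\lesssim\lambda Q_k,\qquad\gamma\{|z|\le CK^k,\ |z_\theta|\le\lambda\}\lesssim\lambda Q_k.$$

(b) $\sum_{|z|\le K^r}\sigma_k(z)/|z|\lesssim2^{r-k}$ for $0\le r\le k+1$.

(c) For $k\ge0$ we have $g_k\ge0$, $\int g_k\,d\theta\lesssim1$, $1\lesssim Q_k\lesssim K^k$ and $Q_k-Q_{-1}\gtrsim Q_k$.
\end{lemma}

\begin{proof}
(a) Let $a_i=\#\{w\in\DD_k:w_\theta\in[i,i+1)\}$. By (\ref{ss}), $Q_k\approx K^{-k}\sum a_i^2$. This gives the first bound and, by Cauchy--Schwarz, the second. The third follows from the second and (\ref{fac}) with $s=k$, since only $O(1)$ values of the upper part $z$ occur.

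(b) If $w,w'$ have different leading digits and $|w-w'|\le K^r$, then a coordinate of $w$ is within $K^r$ of a multiple of $K^{k-1}$. The proportion of such $w$ in $\DD_k$ is $O(2^{r-k})$, and each has $O(K^r)$ partners $w'$. So $\sigma_k\{|z|\le K^r\}\lesssim2^{r-k}K^r$. Now sum over annuli.

(c) We have $g_k=\int|\widehat\nu|^2(\widehat\varphi(K^{-k}\xi)^2-\widehat\varphi(K^{1-k}\xi)^2)d\xi\ge0$. Also $g_0\gtrsim1$, since $|\widehat\nu|\ge1/2$ near $0$. The rest follows from $f_k\le K^k$, (\ref{Qk}), (\ref{ang}) and (b).
\end{proof}

\section{Outline of the proof}\label{s3}

\begin{proposition}\label{P1}
There are $p\in(1,2]$ and a nonnegative $h\in L^p(d\theta)$ such that for $k\ge1$, $n\ge0$,
\begin{gather}
\|g_k-h\|_1\lesssim K^{-ck},\qquad\|g_k\|_p\lesssim1,\qquad\|Q_k\|_p\lesssim k,\label{conv}\\
\int\!\!\int_{-10}^{10}|\sigma_k*f_n(x)-h|\,dx\,d\theta\lesssim(n+1)K^{-ck}.\label{equi}
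\end{gather}
\end{proposition}

Let $\II=[\arctan(1/K),\pi/4]$, and define
$$X(\theta)=\sup_{k\ge0}\frac{Q_k(\theta)}{(k+1)h(\theta)}\gtrsim\frac1{h(\theta)}.$$

\begin{proposition}\label{P2}
$X\in L^q(\II)$ for all $0<q<1$. If no projection of $E_\infty$ is a finite union of intervals, or if $A(x)B(x)$ has a nonzero root that is not a root of unity, then $X\in L^q(\II)$ for some $q>1$.
\end{proposition}

\begin{proposition}\label{P3}
For each large $N$ there is a function $k_N:\II\to[1,C\log N]$ such that, for $\theta\in\II$ outside a set of measure $O(1/N)$ and all $n\geq0$,
\begin{equation}\label{rec}
L_{n+2N}\le\frac{Ck_NX}{N}+\frac78L_n.
\end{equation}
Moreover, if $\fav(E_n)\lesssim n^{-1/2}$, then $\sup_N\|k_N\|_{L^q(\II)}<\infty$ for all $q<\infty$.
\end{proposition}

These propositions imply the upper bounds in Theorem \ref{main}. Reflecting the set and interchanging $A$ and $B$ preserves the hypotheses, so it suffices to integrate over $[0,\pi/4]$. Suppose that $\tan\theta=K^{-j}\tan\theta'$ with $\theta'\in\II$ and $j\le n$. Then $\pi_\theta E_n$ is covered by $|A|^j$ copies of $\pi_{\theta'}E_{n-j}$ scaled by $K^{-j}\cos\theta/\cos\theta'$. Hence, with $F_n=\int_\II L_n\,d\theta$,
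$$\int_0^{\pi/4}L_n\,d\theta\lesssim K^{-n/2}+F_{\lceil n/2\rceil}.$$
Integrating (\ref{rec}) and using $L_n\le2$, we get
$$
F_{n+2N}\le\frac CN+C\int_\II\min\Big(1,\frac{k_NX}N\Big)d\theta+\frac78F_n.
$$
If the integral is $O(N^{-\alpha})$ for some $0<\alpha\le1$, then $F_n\lesssim n^{-\alpha}$. Indeed, taking $N=\lfloor n/32\rfloor$ gives $F_n\le Cn^{-\alpha}+\frac78F_{n-2N}$, and induction applies because $\frac78\cdot\frac{16}{15}<1$.

Since $k_N\lesssim\log N$ and $X\in L^q$ for $q<1$, every $\alpha<1$ is allowed. So $\fav(E_n)\le C_\epsilon n^{-1+\epsilon}$ for all product sets. The last assertion of Proposition \ref{P3} now applies. If $X\in L^q$ for some $q>1$, H\"older's inequality gives $\int_\II k_NX\lesssim1$, and we may take $\alpha=1$. \qed

\section{Proof of Proposition \ref{P1}}\label{s4}

\begin{lemma}\label{flat}
For $0\le s\le s'\le\infty$ and $r\ge0$,
$$\int\!\!\int_{K^r\le|\xi|\le K^{r+1}}|\widehat{\nu^s}|^2|\widehat{\nu^{s'}}|^2\,d\xi\,d\theta\lesssim K^{(r-s')_+-c\min(r,s)}.$$
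\end{lemma}

\begin{proof}
The set $\DD-\DD$ generates a subgroup of finite index in $\zz^2$, while $|\DD_m|=K^m$. So for a fixed large $m$, $\DD_m$ is not a coset of a subgroup modulo $K^m$. Therefore each congruence $w^1-w^2+w^3-w^4\equiv v\pmod{K^m}$ has at most $K^{3m}-1$ solutions in $\DD_m^4$. Counting solutions of $w^1-w^2+w^3-w^4=0$ in $\DD_s^4$ by blocks of $m$ digits, lowest first, we get $\sum_z\gamma_s(z)^2\lesssim K^{(1-c)s}$.

By monotonicity we may assume $s\le s'\le r$. The function $|\widehat{\mu^s}|^2|\widehat{\mu^{s'}}|^2$ is $K^{s'}\zz^2$-periodic. Its mean is $K^{-s-s'}\sum\gamma_s(z)^2$, because $\gamma_{s'}(K^{s'-s}z)=\gamma_s(z)$. Integrate over the disc of radius $K^{r+1}$ and pass to polar coordinates.
\end{proof}

Let $\mathcal E(\theta)=\int|\widehat\nu|^4d\xi$. The contribution of the $r$-th annulus to $\mathcal E$ is $O(K^{-cr})$ in $L^1$ and $O(K^r)$ in $L^\infty$. Hence $\mathcal E\in L^{q_0}$ for some $q_0>1$. We will use the operator
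$$
D_s\psi(v)=\sum_z\gamma_s(z)\psi(K^sv+z_\theta),\qquad\widehat{D_s\psi}(\xi)=|\widehat{\nu^s}(\xi)|^2\,\widehat\psi(K^{-s}\xi).
$$
It satisfies $\|D_s\psi\|_1\le\|\psi\|_1$, and $\sigma_{k+s}[\psi]=\sigma_k[D_s\psi]$ by (\ref{fac}).

\begin{lemma}\label{unif}
For each $\delta>0$ there is $c>0$ such that $\int_YQ_k\,d\theta\lesssim K^{-ck}$ whenever $|Y|\lesssim K^{-\delta k}$.
\end{lemma}

\begin{proof}
Let $G_\theta=D_s\one_{[-22,22]}$, which is supported in $[-24,24]$. We can majorize the indicator by a sum of $O(1)$ translates of $f_0*\widetilde f_0$, and $D_s(f_0*\widetilde f_0)$ has Fourier transform at most $|\widehat\nu|^2$. Hence $\|G_\theta\|_2^2\lesssim\mathcal E(\theta)$. Since $\|G_\theta\|_1\lesssim1$, we get $\|G_\theta\|_q\lesssim\mathcal E(\theta)^\vartheta$ for $0<\vartheta\le1/2$ and $q=1/(1-\vartheta)$.

Let $N_i=\gamma\{K^i\le|z|\le K^{i+1},\ |z_\theta|\le20\}$, so that $Q_{2k}\lesssim1+\sum_{i\le2k}N_i$. For large $i\le2k$ put $s=\lfloor i/2\rfloor$ and $m=i-s\le k$. If $\theta,\theta'$ lie in an arc $J$ of length $K^{-m}$, then (\ref{fac}) gives
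$$N_i(\theta)\le\sum_{|z|\approx K^m}\gamma(z)G_{\theta'}(z_\theta).$$
By Lemma \ref{basic}(a), the $z$ that contribute for some $\theta\in J$ have total mass $O(Q_k(\theta'))$. Minkowski's inequality and (\ref{ang}) give
$$\int_JN_i^q\,d\theta\lesssim|J|\,Q_k(\theta')^q\,\mathcal E(\theta')^{\vartheta q}.$$
Average over $\theta'\in J$, sum over $J$ and $i$, and apply H\"older's inequality. With $\kappa=1+1/q_0<2$, this yields
$$\|Q_{2k}\|_{1/(1-\vartheta)}\lesssim k\,\|Q_k\|_{1/(1-\kappa\vartheta)}.$$
Thus $\tau(\vartheta)=\limsup k^{-1}\log_K\|Q_k\|_{1/(1-\vartheta)}\le1$ satisfies $2\tau(\vartheta)\le\tau(\kappa\vartheta)$. It follows that $\tau(\kappa^{-r}/2)\le2^{-r}$, so $\tau(\vartheta)<\delta\vartheta$ for some $\vartheta$. Finally, $\int_YQ_k\le\|Q_k\|_{1/(1-\vartheta)}|Y|^\vartheta$.
\end{proof}

\begin{lemma}\label{limit}
There is a nonnegative $h\in L^1$ with the following property. If $\psi_\theta(x)$ vanishes for $|x|>100$ and is 1-Lipschitz in $(\theta,x)$, then
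$$\int\Big|\sigma_k[\psi_\theta]-h(\theta)\int\psi_\theta\,dx\Big|\,d\theta\lesssim K^{-ck}.$$
\end{lemma}

\begin{proof}
Let $\psi,\psi'$ be two such families with $\int\psi_\theta=\int\psi'_\theta$. Fix $\delta>0$ with $K^{2\delta}\le2^{1/4}$, and let $\delta k/2\le s\le s'\le\delta k$. We claim that $\phi_\theta=D_s\psi_\theta-D_{s'}\psi'_\theta$ satisfies
\begin{equation}\label{cauchy}
\int|\sigma_k[\phi_\theta]|\,d\theta\lesssim K^{-ck}.
\end{equation}
The functions $\phi_\theta$ vanish outside $[-102,102]$. Their size and their Lipschitz constant in $\theta$ are $O(2^{k/4})$. By (\ref{ang}) and Lemma \ref{basic}(b), the terms with $|z|\le K^{k/2}$ contribute $O(2^{-k/4})$.

For $|z|>K^{k/2}$, the set $\{\theta:|z_\theta|\le102\}$ consists of two arcs $J$ of length $\approx1/|z|$. Freezing $\phi$ at $\theta'\in J$, using (\ref{ang}) and averaging in $\theta'$, we get
$$\int_J|\phi_\theta(z_\theta)|\,d\theta\lesssim\int_J\big(\|\phi_{\theta'}\|_1+2^{k/4}K^{-k/2}\big)d\theta'.$$
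So by Lemma \ref{basic}, the left side of (\ref{cauchy}) is $\lesssim K^{-ck}+\int Q_k\|\phi_\theta\|_1d\theta$.

For $|\xi|\le K^{s/2}$, both $\widehat{D_s\psi}$ and $\widehat{D_{s'}\psi'}$ equal $|\widehat\nu|^2\int\psi_\theta+O(|\xi|K^{-s})$. For larger $\xi$ we use Lemma \ref{flat} and $|\widehat\psi(y)|,|\widehat{\psi'}(y)|\lesssim\min(1,1/|y|)$. This gives $\int\|\phi_\theta\|_2^2d\theta\lesssim K^{-ck}$. Thus the bounded quantity $\|\phi_\theta\|_1$ is exponentially small off an exponentially small set, and Lemma \ref{unif} gives (\ref{cauchy}).

Now $\sigma_k[\phi]=\sigma_{k+s}[\psi]-\sigma_{k+s'}[\psi']$. Taking $\psi=\psi'=\varphi$ and $s'=s+1$ shows that $\sigma_k[\varphi]$ converges exponentially fast in $L^1$ to some $h$. Taking $s'=s$ and $\psi'_\theta=(\int\psi_\theta)\varphi$, whose Lipschitz constant is $O(1)$, completes the proof.
\end{proof}

By (\ref{Qk}), the lemma gives $\|g_k-h\|_1\lesssim K^{-ck}$. Interpolating with $\|g_k\|_\infty\lesssim K^k$, we see that $\sum\|g_{k+1}-g_k\|_p<\infty$ for some $p\in(1,2]$. This proves (\ref{conv}). The lemma also gives (\ref{equi}) for $n=0$.

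For general $n$, let $\Delta=D_s(f_n-f_0)$. This function is supported in $[-12,12]$, $\|\Delta\|_1\le2$, and
$$|\widehat\Delta(\xi)|=|\widehat{\nu^s}(\xi)|\,|\widehat\nu(\xi)|\,|\widehat\varphi(K^{-s-n}\xi)-\widehat\varphi(K^{-s}\xi)|.$$
Splitting at $|\xi|=K^{s/2}$ as above gives $\int\|\Delta\|_2^2d\theta\lesssim(n+1)K^{-cs}$. By (\ref{fac}),
$$
\int_{-10}^{10}|\sigma_{k+s}*(f_n-f_0)|\,dx\le\int|\Delta(v)|\,K^s\sigma_k\{|z_\theta-v|\le10K^{-s}\}\,dv .
$$
Apply Lemma \ref{limit} to $O(K^s)$ bump functions of height $K^s$ and width $O(K^{-s})$. It shows that the factor multiplying $|\Delta(v)|$ is at most $Ch+\eta(\theta)$ for all $|v|\le12$, where $\int\eta\lesssim K^{3s-ck}$. By H\"older's inequality, the integral in $\theta$ is therefore $\lesssim((n+1)K^{-cs})^{1/p'}+K^{3s-ck}$, where $1/p+1/p'=1$. Taking $s$ to be a small multiple of $k$ proves (\ref{equi}). \qed

\section{Proof of Proposition \ref{P3}}\label{s5}

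In this section we use the first assertion of Proposition \ref{P2}, whose proof in Section \ref{s6} depends only on Proposition \ref{P1}.

\subsection{Truncated energies}

Let $\mathcal Tu(x)=\sum_{d\in\DD}u(Kx-d_\theta)$, so that $f_n=\mathcal Tf_{n-1}$. The symmetric forms $\langle u,v\rangle_k=\int u\,(\sigma_k*v)\,dx$ satisfy $\langle\mathcal Tu,\mathcal Tv\rangle_k=\langle u,v\rangle_{k+1}$. Put
$$
P_n(x)=\sum_{d\ne d'}f_{n-1}(Kx-d_\theta)f_{n-1}(Kx-d'_\theta),\qquad
T_{k,n}=\int P_n\min(1,\sigma_k*\one_{S_n})\,dx,
$$
and note that $\int P_n\,dx=g_n$. For $\Lambda>0$ let
$$u_n=\Lambda(1-e^{-f_n/\Lambda}),\qquad v_n=f_n-u_n,\qquad\varepsilon_n=\mathcal Tu_{n-1}-u_n.$$
Fix $x$, and let $Z$ be a sum of $K$ independent Bernoulli variables with means $u_{n-1}(Kx-d_\theta)/\Lambda$. Then $\varepsilon_n(x)=\Lambda\,\mathbb E(Z-1)_+$. Since $Z(Z-1)/K\le(Z-1)_+\le Z(Z-1)$, we obtain
\begin{equation}\label{eps}
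0\le\Lambda\varepsilon_n\le P_n,\qquad\langle u_{n-1},u_{n-1}\rangle_1\le K\Lambda\|\varepsilon_n\|_1,\qquad\sum_{n\geq1}\|\varepsilon_n\|_1\le1.
\end{equation}
The last bound holds because $\|\varepsilon_n\|_1=\|u_{n-1}\|_1-\|u_n\|_1$. As $u_n+\varepsilon_n=\mathcal Tu_{n-1}\le K\Lambda\one_{S_n}$,
\begin{equation}\label{step}
\langle u_{n-1},u_{n-1}\rangle_{k+1}\le\langle u_n,u_n\rangle_k+2K\Lambda\langle\varepsilon_n,\one_{S_n}\rangle_k .
\end{equation}
The last term can be bounded in two ways, by (\ref{eps}) and Lemma \ref{basic}(a):
\begin{equation}\label{two}
\langle\varepsilon_n,\one_{S_n}\rangle_k\le\|\varepsilon_n\|_1\,\sigma_k\{|z_\theta|\le20\},\qquad\Lambda\langle\varepsilon_n,\one_{S_n}\rangle_k\lesssim Q_kT_{k,n}.
\end{equation}

Let $m=\lceil C_0\log N\rceil$ with $C_0$ large. Iterate (\ref{step}) from $\langle u_n,u_n\rangle_m$ down to $\langle u_{n+m-1},u_{n+m-1}\rangle_1$, and sum over $N<n\le2N$. Given $1\le\kappa\le m$, use the first bound in (\ref{two}) for $k\le\kappa$ and the second for $k>\kappa$. With $\overline T_k=N^{-1}\sum_{N<n\le3N}T_{k,n}$, we find
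\begin{equation}\label{upper}
\sum_{N<n\le2N}\langle u_n,u_n\rangle_m\le C_1\Lambda Q_\kappa+C_1N\sum_{\kappa<k<m}Q_k\overline T_k.
\end{equation}
Define $k_N(\theta)$ to be the least $\kappa\in[1,m]$ for which the last term is at most $Nh/8$. This does not depend on $\Lambda$. Now choose $\Lambda=Nh/(16C_1Q_{k_N})$, so that $1/\Lambda\lesssim k_NX/N$ and the right side of (\ref{upper}) is less than $Nh/4$.

By (\ref{conv}), (\ref{equi}) and $1/h\in L^{1/2}(\II)$, outside a subset of $\II$ of measure $O(1/N)$ we have
$$N^{-3}\le h\le N,\qquad Q_{2N}\le N^2,\qquad\int_{-10}^{10}|\sigma_m*f_n-h|\,dx\le N^{-20}\quad(n\le2N).$$
Fix such a $\theta$. Then $\Lambda\lesssim N^2$. For $n\le2N$ we have $\langle u_n,f_n\rangle_m\ge h\|u_n\|_1-\Lambda N^{-20}$. Also $\sigma_m*u_n\le h+\min(|\sigma_m*f_n-h|,C\Lambda Q_m)$, so Cauchy--Schwarz gives
$$\langle v_n,u_n\rangle_m\le h\|v_n\|_1+Q_n^{1/2}(C\Lambda Q_mN^{-20})^{1/2}.$$
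Subtracting, we see that $\langle u_n,u_n\rangle_m\ge h/4$ whenever $\|v_n\|_1\le1/4$. By (\ref{upper}), there must be an $n_0\le2N$ with $\|v_{n_0}\|_1>1/4$.

Since $v_{n_0}\le\min(f_{n_0},f_{n_0}^2/2\Lambda)$, the set $Y=\{f_{n_0}\ge\Lambda/4\}$ satisfies $\int_Yf_{n_0}\ge1/8$. By (\ref{ss}), at least one eighth of the squares of $E_{n_0}$ project into the $CK^{-n_0}$-neighbourhood of $Y$. There the Hardy--Littlewood maximal function of $\nu$ is $\gtrsim\Lambda$, so this neighbourhood has measure $O(1/\Lambda)$. Each remaining square contributes at most $K^{-n_0}L_n$ to $L_{n_0+n}$. Hence $L_{n+2N}\le L_{n+n_0}\le C/\Lambda+\frac78L_n$, which is (\ref{rec}).

\subsection{Triple overlaps}

To bound $k_N$ we show that a line meeting two given parts of the set rarely meets a third.

\begin{lemma}\label{UI}
If $0\le G(\theta,x)\le1$ and $\iint_{|x|\le10}G\le\eta\le1$, then $\iint P_nG\lesssim n\eta^c$.
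\end{lemma}

\begin{proof}
Choose $m\ge1$ with $K^m\approx\eta^{-1/4}$, and let $\lambda=K^{\delta m}$ with $\delta\le1/2$ small. If $n\le m$, use $P_n\lesssim K^{2m}$. Otherwise let $f=f_{n-m}$ and $u=\min(f,\lambda)$. Expanding $P_n$ by (\ref{ss}) into pairs from $\DD_m$ gives
$$\int P_nG\,dx\le K^{2m}\lambda^2\int_{-10}^{10}G\,dx+2\langle f-u,f\rangle_m.$$
Since $\langle f,f\rangle_m=g_n$ and $\|f-u\|_1\le\min(1,Q_n/\lambda)$,
$$\langle f-u,f\rangle_m\le|g_n-h|+h\min(1,Q_n/\lambda)+\lambda\int_{-10}^{10}|\sigma_m*f-h|\,dx.$$
Integrate in $\theta$, using Proposition \ref{P1} and H\"older's inequality.
\end{proof}

\begin{lemma}\label{triple}
Assume $\fav(E_n)\lesssim n^{-1/2}$. Then for every $M$ we have $\int T_{k,n}\,d\theta\le C_Mk^{-M}$ whenever $1\le k\le(\log n)^2$.
\end{lemma}

\begin{proof}
Since $T_{k,n}\le g_n$, we may assume that $k$ is large. Let $s=k^{M'}$ with $M'$ a large integer, and let $l=2s^2$. Then $n\ge4l$.

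\emph{Step 1: passing to level $4l$.} Expand $P_n$ by (\ref{ss}) into terms indexed by pairs $w,w'\in\DD_{4l}$ with different leading digits, and let $z=w-w'$. By (\ref{ang}) and Lemma \ref{basic}(b), the terms with $|z|\le K^{2l}$ have total integral $O(2^{-2l})$ in $(\theta,x)$.

A term with $|z|>K^{2l}$ consists of $K^{2(n-4l)}$ pairs from $\DD_n$. By (\ref{ang}) it has integral $O(K^{-4l}/|z|)$. It lives on two antipodal pieces of the $(\theta,x)$-plane, each of diameter $O(K^{-2l})$, and the corresponding term of $P_{4l}$ has integral $\gtrsim K^{-4l}/|z|$ on each piece. For $(\theta,x)$ and $(\theta',x')$ in the same piece, the value of $\sigma_k*\one_{S_n}$ at the first point is at most that of $\sigma_k*\one_{S_l}$ at the second, because $CK^{k-2l}\le K^{-l}$. Hence
\begin{equation}\label{lev}
\int T_{k,n}\,d\theta\lesssim2^{-2l}+\iint P_{4l}\min(1,\sigma_k*\one_{S_l})\,dx\,d\theta.
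\end{equation}

\emph{Step 2: a linear majorant for $\one_{S_l}$.} The intervals of the grid $K^{-is}\zz$ form generation $i$. Call such an interval $J$ alive if it meets $S_{is}$, and thin if its living children cover at most half of it. The set $S_{(i+1)s}$ is a union of translates of $K^{-is}S_s$, and by (\ref{ss}) at most $64\min_Jf_{is}$ of them meet $J$. So if $J$ is not thin, then $f_{is}\gtrsim1/L_s$ on $J$.

Let $t(J)$ be the number of thin proper ancestors of $J$. The sum of $2^{t(J)}|J|$ over the living $J$ of generation $i$ does not increase with $i$. Hence the set $Y$ of points of $S_l$ that lie in thin intervals in at least $s$ of the generations $0,\dots,2s-1$ has measure $O(2^{-s})$. With $\overline f=(2s)^{-1}\sum_{i<2s}f_{is}$, we conclude that
$$\one_{S_l}\le CL_s\overline f+\one_Y.$$
By (\ref{equi}), on $[-10,10]$ we have $\sigma_k*\one_{S_l}\le CL_sh+G$, where $G\ge0$ and $\iint G\lesssim lK^{-ck}+K^k2^{-s}$.

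\emph{Step 3.} Insert this in (\ref{lev}). By Lemma \ref{UI}, the contribution of $\min(1,G)$ is exponentially small in $k$. The other contribution is at most
$$
\int g_{4l}\min(1,CL_sh)\,d\theta\lesssim\Big(\int(L_sh)^{1/2}d\theta\Big)^{1/p'}\lesssim\fav(E_s)^{1/(2p')}\lesssim k^{-M'/(4p')}.\qedhere
$$
\end{proof}

We can now finish the proof of Proposition \ref{P3}. If $k_N(\theta)>\kappa$, then $\sum_{\kappa<k<m}Q_k\overline T_k\gtrsim h$. So for any $M\geq1$, either $h\lesssim\kappa^{-M}$, or for some $k\in(\kappa,m)$ we have $Q_k>k^{M+2}$ or $\overline T_k>k^{-2M-4}$. By Chebyshev's inequality, Lemma \ref{triple} and $1/h\in L^{1/2}(\II)$, the set of such $\theta$ has measure at most $C_M\kappa^{-M/2}$, uniformly in $N$. \qed

\section{The Riesz product argument}\label{s6}

\subsection{A lower bound for Riesz products}

For $y\in\rr$ write $\yy=(y\cos\theta,y\sin\theta)$. Define
$$
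W_l(\xi)=\prod_{r=0}^{l-1}K^{-1}\big|A(e(K^r\xi_1))B(e(K^r\xi_2))\big|^2=\sum_z\gamma_l(z)e(z\cdot\xi).
$$
Let $R=20K$, and let $\mathcal K$ be the class of probability densities $b$ on $\rr$ with $\widehat b$ supported in $[-R,R]$.

\begin{proposition}\label{P4}
Let $\theta_0\in\II$. There are a neighbourhood $\II'$ of $\theta_0$ in $\II$ and numbers $0<\alpha\le\beta\le1$ with the following property. Let $l=C_0j$, where $C_0\geq2$ is any fixed integer. Then for $\theta\in\II'$ outside a set of measure $K^{-\beta j+o(j)}$,
$$\int b(y)W_l(\yy)\,dy\ge K^{-\alpha j-o(j)}\qquad\text{for all }b\in\mathcal K.$$
Under either of the extra hypotheses of Proposition \ref{P2}, one can take $\alpha<\beta$.
\end{proposition}

This implies Proposition \ref{P2}. The function $|\widehat\nu(y)|^2(\widehat\varphi(K^{-k}y)^2-\widehat\varphi(Ky)^2)$ is $Q_k-Q_{-1}$ times an element of $\mathcal K$. By (\ref{Qk}), its integral against $W_l(\yy)$ is
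$$Q_{k+l}-Q_{l-1}\le(k+1)h+\sum_{i\ge l}|g_i-h|.$$
If $C_0$ is large, then by (\ref{conv}) the last sum is at most $K^{-2j}$ off a set of measure $O(K^{-2j})$. By Lemma \ref{basic}(c), it follows that $X\le K^{\alpha j+o(j)}$ on $\II'$ off a set of measure $K^{-\beta j+o(j)}$. So $X\in L^q(\II')$ for $q<\beta/\alpha$, and we conclude by compactness of $\II$.

\subsection{The cohomological obstruction}

Factoring $A(x)$, we obtain the Fourier series
$$\ell_A(x):=\log|A(e(x))|^2=2m_A+\sum_{k\ne0}c_A(k)e(kx).$$
Here $c_A$ is real and even, and $|c_A(k)|\lesssim1/|k|$. The number $m_A\ge0$ is the logarithmic Mahler measure of $A(x)$. By Kronecker's theorem, $m_A=0$ exactly when all nonzero roots of $A(x)$ are roots of unity. Set $c_A=0$ off $\zz$, and let
$$C_A(u)=\sum_{i\in\zz}c_A(K^iu)\qquad(u\ne0).$$
This function is supported on $\zz[1/K]$, and $C_A(Ku)=C_A(u)$. We use the same notation for $B$.

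\begin{lemma}\label{rigid}
Assume that $m_A=m_B=0$ and that no projection of $E_\infty$ is a finite union of intervals. Then for each $t_0>0$ there is a finite set $U=-U\subset\rr\setminus\{0\}$ such that
$$\inf_{x\in\rr}\sum_{u\in U}|C_A(t_0u)+C_B(u)e(ux)|^2>0.$$
\end{lemma}

\begin{proof}
Suppose not. The characters of the discrete group $\rr$ form a compact set, so there is a character $\chi$ with
\begin{equation}\label{chi}
C_A(t_0u)+C_B(u)\chi(u)=0\qquad\text{for all }u\ne0.
\end{equation}
If $C_B\equiv0$, then $C_A\equiv0$, and we may take $t_0=1$, $\chi=1$ and, below, $x_0=0$, $m=1$.

Otherwise $t_0$ is rational. The support of $C_B$ generates a group $g\zz[1/K]$ with $g\in\mathbb N$ coprime to $K$. On this group (\ref{chi}) forces $\chi(u)=\pm1$ and $\chi(Ku)=\chi(u)$. If $\chi(g)=1$, put $x_0=0$. If $\chi(g)=-1$, then $K$ is odd, and we put $x_0=1/(2g)$. Either way $\chi(u)=e(ux_0)$ on $g\zz$, and $K^mx_0\equiv x_0\pmod1$ for some $m\ge1$.

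Write $t_0=q_2/q_1$ with $q_1,q_2\in\mathbb N$. Let $M=K^m$ and
$$P(y)=\prod_{r=0}^{m-1}A(e(K^rq_1y))\,B(e(K^r(q_2y+x_0))).$$
The function $F=\log|P|^2$ has Fourier coefficients
$$\widehat F(k)=\sum_{r<m}\big[c_A(K^{-r}k/q_1)+c_B(K^{-r}k/q_2)e(kx_0/q_2)\big].$$
Suppose that $M\nmid k$. The phase $e(M^ikx_0/q_2)$ is the same for all $i$ for which $M^ik/q_2$ is an integer, and it equals $\chi(k/q_2)$ if $C_B(k/q_2)\ne0$. Hence
\begin{equation}\label{cob}
\sum_{i\ge0}\widehat F(M^ik)=C_A(k/q_1)+C_B(k/q_2)\chi(k/q_2)=0.
\end{equation}

Let $\lambda(y)$ be the order of vanishing of $P$ at $y\in\rr/\zz$. All nonzero roots of $P$, as a polynomial in $e(y)$, are roots of unity. Therefore $\widehat F(k)=-\widehat\lambda(k)/|k|$, where $\widehat\lambda(k)=\sum_y\lambda(y)e(-ky)$. Define
$$\kappa(y)=\sum_{i\ge1}M^{-i}\sum_{M^ix=y}\lambda(x).$$
This is a nonzero, nonnegative function of finite support, since rational points have finite orbits. We claim that
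\begin{equation}\label{kap}
\kappa(My)=\kappa(y)+\lambda(y).
\end{equation}
The $k$-th Fourier coefficient of the right side is $\sum_{i\ge0}M^{-i}\widehat\lambda(M^ik)$. If $M\mid k$, this is $M\widehat\kappa(k/M)$. If $M\nmid k$, it is $0$ by (\ref{cob}). These are the coefficients of the left side, which proves (\ref{kap}).

Every $y$ has an iterated preimage outside the support of $\kappa$, so (\ref{kap}) shows that $\kappa$ takes integer values. Let $H(y)=\prod_x(1-e(y-x))^{\kappa(x)}$. By (\ref{kap}), $P(y)$ and $H(My)/H(y)$ agree up to a unimodular multiple of a power of $e(y)$.

The support of $\kappa$ is invariant under $y\mapsto My$, so it contains a point $y_*$ of some period $n$. Then
$$\prod_{i<n}|P(M^iy_*)|=\lim_{y\to y_*}\Big|\frac{H(M^ny)}{H(y)}\Big|=M^{n\kappa(y_*)}.$$
But $|P|\le M$. Hence $\kappa(y_*)=1$, and each factor $A(\cdot)$, $B(\cdot)$ on the left is a sum of equal terms. Translating by $y_*$ therefore removes the shift $x_0$:
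$$
P_0(y):=\prod_{r<mn}A(e(K^rq_1y))B(e(K^rq_2y))=e(\tau y)\frac{H(y_*+M^ny)}{H(y_*+y)}
$$
for some $\tau\in\zz$. The constant factor is $1$, as one sees at $y=0$. Telescoping, we get
$$
\int e\big(y(q_1x_1+q_2x_2)\big)\,d\mu(x)=\prod_{i\ge1}\frac{P_0(M^{-ni}y)}{M^n}=\frac{e(\tau'y)H(y_*+y)}{H'(y_*)\,y}
$$
for some real $\tau'$. So the derivative of the image of $\mu$ under $x\mapsto q_1x_1+q_2x_2$ is a finite combination of point masses. That image is then a step function, and its support is a finite union of intervals. This contradicts the hypothesis.
\end{proof}

\subsection{The change of measure}

We begin the proof of Proposition \ref{P4}. Let $j$ be large, and put
$$i_0=\lfloor j^{1/4}\rfloor,\qquad N=K^{2i_0}=K^{o(j)},\qquad s=2i_0+1.$$
Let $\ell_A^N$ be the partial sum of the Fourier series of $\ell_A$ over $|k|\le N$. Let $Z$ be the $K^{-i_0}$-neighbourhood of the real zeros of $A(e(x))B(e(x))$. Summing by parts in the series for each root, we find
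\begin{equation}\label{trunc}
|\ell_A^N|\lesssim\log N\ \text{ everywhere},\qquad|\ell_A-\ell_A^N|\lesssim K^{-i_0}\ \text{ off }Z,
\end{equation}
and likewise for $B$. Define
$$\SS(y)=\sum_{0\le r<j-s}\big[\ell_A^N(K^ry\cos\theta)+\ell_B^N(K^ry\sin\theta)\big].$$

If the hypotheses of Lemma \ref{rigid} fail, we take $\psi=0$, $a=0$ and $\II'=\II$ in what follows. If they hold, take $U$ from that lemma with $t_0=\tan\theta_0$, and let
$$\psi_0(\xi)=\sum_{u\in U}\big[C_A(t_0u)e(t_0u\xi_1)+C_B(u)e(u\xi_2)\big].$$
After multiplying $U$ by a power of $K$, the frequencies of this real polynomial are nonzero integer points on the axes. Let $\psi$ be the positive multiple of $\psi_0$ whose coefficients have absolute sum $1$. From now on constants may depend on $\psi$, but not on the parameter $a\in(0,1/2)$.

Let $M\ge1$ bound the frequencies of $\psi$. Fix an integer $G$ with $K^G\ge16KM$, and let $\JJ=G\zz\cap[\sqrt j,j/2]$.

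\begin{lemma}\label{corr}
If the hypotheses of Lemma \ref{rigid} hold, then for $\theta$ in a neighbourhood $\II'$ of $\theta_0$ and $j$ large,
$$\int\SS(y)\psi(K^r\yy)b(y)\,dy\ge c\qquad(r\in\JJ,\ b\in\mathcal K).$$
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $j\to\infty$ and $\theta\to\theta_0$. The frequencies of $\psi_0(K^r\yy)$ are $K^r(u\sin\theta_0+o(1))$, $u\in U$. The $A$-part of $\SS$ has the form $\sum_k\tilde c(k)e(ky\cos\theta)$. Since $\widehat b$ is supported in $[-R,R]$, only $O(1)$ values of $k$ contribute to the integral. Each satisfies $K^{-r}k=t_0u+o(1)$ for some $u\in U$.

If $K^{-r}k=t_0u$, then $\tilde c(k)=C_A(t_0u)+o(1)$. Otherwise write $k=K^ik_*$ with $K\nmid k_*$, so that $|\tilde c(k)|\lesssim1/|k_*|$. This is $o(1)$, because the numbers $K^ik_*$ with $i\in\zz$ and $k_*$ bounded do not accumulate at $t_0u$. The $B$-part is treated in the same way. Hence
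$$\int\SS(y)\psi_0(K^r\yy)b\,dy=\int\psi_0(K^r\yy)^2b\,dy+o(1).$$
The terms of $\psi_0(K^r\yy)$ with different $u$ are orthogonal in $L^2(b)$. So the last integral equals $\int\sum_u|C_A(t_0u)+C_B(u)e(ux)|^2b\,dy$, where $x=K^ry(\sin\theta-t_0\cos\theta)$. Now apply Lemma \ref{rigid}.
\end{proof}

Our new weight is the positive function
$$\RR(\xi)=\prod_{r\in\JJ}\big(1+a\psi(K^r\xi)\big)=\sum_\omega c_\omega e(\omega\cdot\xi).$$
We expand the product without collecting terms. The \emph{indices} of a term are the $r$ at which it uses $\psi$, and its \emph{order} is the number of its indices. For $\theta\in\II$ we have $\cos\theta,\sin\theta\ge1/(2K)$. So a term with largest index $r$ satisfies
\begin{equation}\label{lac}
K^r/(4K)\le|\omega_\theta|\le|\omega|\le2MK^r.
\end{equation}
Let $\Xi_d(u)$ be the sum of $|c_\omega|$ over the terms of order $d$ with $|\omega_\theta+u|\le R$. Put $\Xi_{\ge d}=\sum_{d'\ge d}\Xi_{d'}$ and $\Xi=\Xi_{\ge0}$. Below, $v$ always denotes $(1,0)$ or $(0,1)$.

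\begin{lemma}\label{sparse}
For $\theta\in\II$ and $d,r,i\ge0$ we have $\Xi_d\le a^d$ and
$$\sum_{|k|\le K^i}\Xi_{\ge d}(kK^rv_\theta)\lesssim a^d2^i.$$
\end{lemma}

\begin{proof}
For $d\geq1$, (\ref{lac}) shows that $u$ determines the largest index of any term counted in $\Xi_d(u)$. Summing over the frequency chosen at that index gives $\sup\Xi_d\le a\sup\Xi_{d-1}$.

In the second sum, (\ref{lac}) shows that no index exceeds $r+i+G$. Split each term into a high part, with indices greater than $r-G$, and a low part. At most $i+3$ indices are available to the high part, and the high part determines $k$ up to $O(1)$ choices. Given $k$ and a high part of order $d'$, the admissible low parts have total weight at most $2a^{(d-d')_+}$. So the sum is $\lesssim\sum_{d'}\binom{i+3}{d'}a^{d'+(d-d')_+}\lesssim a^d2^i$.
\end{proof}

Let $\mathcal Z=\{kK^rv:|k|\le N,\ 0\le r<j\}$. For $\zeta\in\mathcal Z$ put
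$$\mathcal N_\zeta(\theta)=\sum_{z\ne0,\ K^jz\ne-\zeta}\gamma_{l-j}(z)\,\Xi\big((\zeta+K^jz)_\theta\big).$$

\begin{lemma}\label{res}
With $p$ as in Proposition \ref{P1}, outside a subset of $\II$ of measure $(1+a^p)^jK^{-j+o(j)}$ we have $\mathcal N_\zeta\le N^{-2}$ for all $\zeta\in\mathcal Z$.
\end{lemma}

\begin{proof}
For each $z$ in the sum, $|\zeta+K^jz|\gtrsim K^j|z|/N^2$. This is clear if $|z|\ge2N$ or $r<j-s$. In the remaining case, $\zeta+K^jz$ is a nonzero point of $K^{j-s}\zz^2$. The frequencies $\omega=O(K^{j/2})$ are negligible by comparison.

By Lemma \ref{sparse}, $\Xi^p\le(j+1)\sum_da^{d(p-1)}\Xi_d$. The terms of order $d$ have total weight at most $\binom jda^d$. So (\ref{ang}) gives
$$\int_\II\Xi\big((\zeta+K^jz)_\theta\big)^pd\theta\le(1+a^p)^jK^{-j+o(j)}/|z|.$$
The integrand vanishes unless $|z_\theta|\le N$.

Consider the part of $\mathcal N_\zeta$ with $K^k\le|z|<K^{k+1}$, where $k\le l$, on an arc $J\subset\II$ of length $\approx K^{-k}$. By Lemma \ref{basic}(a), the $z$ that contribute have mass $O(N\inf_JQ_k)$. By Minkowski's inequality, the $p$-th power of this part has integral at most $(1+a^p)^jK^{-j+o(j)}\int_JQ_k^p$ over $J$. Summing over $J$ and $k$ and using (\ref{conv}), we get $\int_\II\mathcal N_\zeta^p\le(1+a^p)^jK^{-j+o(j)}$. Since $|\mathcal Z|=K^{o(j)}$, Chebyshev's inequality finishes the proof.
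\end{proof}

\subsection{Proof of Proposition \ref{P4}}

Fix $\theta\in\II'$ outside the exceptional set of Lemma \ref{res}, and fix $b\in\mathcal K$. Define
$$d\rho_0=b(y)\RR(\yy)\,dy,\qquad d\rho=W_{l-j}(K^j\yy)\,d\rho_0,$$
so that
$$\int b\,W_l(\yy)\,dy=\int\frac{W_j(\yy)}{\RR(\yy)}\,d\rho.$$
Write $\rho(\zeta)=\int e(\zeta\cdot\yy)\,d\rho$, and similarly for $\rho_0$. Then $|\rho_0(\zeta)|\le\Xi(\zeta_\theta)$, and $\rho_0$ is a probability measure by (\ref{lac}). Expanding $W_{l-j}$, we get for $\zeta\in\mathcal Z$
\begin{equation}\label{coef}
\rho(\zeta)=\rho_0(\zeta)+\gamma_{l-j}(-K^{-j}\zeta)\one_{\zeta\ne0}+O(N^{-2}).
\end{equation}
The middle term is absent unless $\zeta\in K^j\zz^2$. In particular $\rho$ has mass $1+O(N^{-2})$.

Let $Y$ be the set of $y$ such that $K^ry\cos\theta$ or $K^ry\sin\theta$ lies in $Z$ for some $0\le r<j$. We can majorize $\one_Z$ by a sum of $O(1)$ translated Fej\'er kernels of degree at most $K^{i_0}$, with coefficients $O(K^{-i_0})$. By (\ref{fac}),
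$$\gamma\{z\in\zz v:|z|\le K^{i_0}\}\lesssim\max(|A|,|B|)^{i_0}\le(K/2)^{i_0}.$$
So (\ref{coef}) and Lemma \ref{sparse} give
$$\rho(Y)\lesssim K^{-i_0}\sum_{r<j}\sum_v\sum_{|k|\le K^{i_0}}|\rho(kK^rv)|\lesssim j2^{-i_0}.$$

Put $\SS'=\SS-a\sum_{r\in\JJ}\psi(K^r\yy)$. We use (\ref{trunc}), the inequality $\log(1+x)\le x$, and the fact that the last $s$ factors of $W_j$ cost only $O(s\log N)=o(j)$. They give
$$\log\frac{W_j(\yy)}{\RR(\yy)}\ge-j\log K+\SS'(y)-o(j)\qquad(y\notin Y).$$
The frequencies of $\SS'$ lie in $\mathcal Z$ and have length less than $K^j$. Its coefficients have absolute sum $O(j\log N)$. Hence $\int_{Y^c}\SS'd\rho=\int\SS'd\rho_0+o(1)$ by (\ref{coef}). Since $\rho(Y^c)=1+O(j2^{-i_0})$, Jensen's inequality on $Y^c$ yields
\begin{equation}\label{jensen}
\int b\,W_l(\yy)\,dy\ge K^{-j}\exp\Big(\int\SS'\,d\rho_0-o(j)\Big).
\end{equation}

To evaluate $\int\SS\,d\rho_0$, sort the terms of $\RR$ by order.
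\begin{itemize}
\item Order $0$ contributes $2(j-s)(m_A+m_B)+O(1)$.
\item Order $1$ contributes at least $ca|\JJ|$, by Lemma \ref{corr}.
\item By Lemma \ref{sparse} and $|c_A(k)|,|c_B(k)|\lesssim1/|k|$, the higher orders contribute at most $Cj\sum_iK^{-i}2^ia^2\lesssim a^2j$ in absolute value.
\end{itemize}
Also $|\int\psi(K^r\yy)\,d\rho_0|\le\sup\Xi_{\ge1}\le2a$ for $r\in\JJ$. Since $|\JJ|\approx j$, we obtain
$$\int\SS'\,d\rho_0\ge\big(2m_A+2m_B+ca-Ca^2\big)j-o(j).$$

If $a=0$, then (\ref{jensen}) and Lemma \ref{res} prove the proposition with $\beta=1$ and $\alpha=\max(\frac12,1-2(m_A+m_B)/\log K)$. Here $\alpha<1$ if $m_A+m_B>0$. Under the hypotheses of Lemma \ref{rigid}, they prove it with
$$\alpha=1-\frac{ca-Ca^2}{\log K},\qquad\beta=1-\frac{a^p}{\log K}.$$
Since $p>1$, we have $\alpha<\beta$ when $a$ is small. \qed

\section{The lower bounds}\label{s7}

Since $\int f_n=1$, we have $1\le|S_n|Q_n\lesssim L_nQ_n$. So for any set $J$ of angles,
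\begin{equation}\label{CS}
\int_JL_n\,d\theta\gtrsim|J|^2\Big/\int_JQ_n\,d\theta.
\end{equation}
With Lemma \ref{basic}(c), this recovers Mattila's bound $\fav(E_n)\gtrsim1/n$.

Now suppose that $T=\pi_{\theta_0}E_\infty$ is a finite union of intervals. As $T$ is infinite, $|T|>0$. Comparing measures shows that the union $K^kT=\bigcup_{w\in\DD_k}(w_{\theta_0}+T)$ is disjoint up to null sets. Hence any unit interval contains $w_{\theta_0}$ for only $O(1)$ elements $w\in\DD_k$.

Let $w,w'$ have different leading digits $d,d'$, and suppose that $|(w-w')_{\theta_0}|\le\lambda$ with $\lambda\ge1$. The set $K^{k-1}(d_{\theta_0}+T)$ contains $w_{\theta_0}+T$ and is essentially disjoint from $w'_{\theta_0}+T$. So $w_{\theta_0}$ is within $O(\lambda)$ of one of the $O(1)$ endpoints of that set. It follows that $\sigma_k\{|z_{\theta_0}|\le\lambda\}\lesssim\lambda^2K^{-k}$. Splitting into annuli $|z|\approx K^r$ and using (\ref{Qk}) and (\ref{ang}), we get for $0<\eta\le1$
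$$
\int_{|\theta-\theta_0|\le\eta}g_k\,d\theta\lesssim\sum_{r\le k}K^{-k}(1+\eta K^r)^2\min(\eta,K^{-r})\lesssim kK^{-k}\eta+\eta^2.
$$
Hence $\int_{|\theta-\theta_0|\le\eta}Q_n\,d\theta\lesssim n\eta^2$ for $1/n\le\eta\le1$. By (\ref{CS}), each set $\{\eta/2<|\theta-\theta_0|\le\eta\}$ with $\eta$ in this range contributes at least $c/n$ to $\fav(E_n)$. Summing over dyadic $\eta$ gives $\fav(E_n)\gtrsim n^{-1}\log n$, and completes the proof of Theorem \ref{main}. \qed

\end{document}
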